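\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Isomorphisms of cylinders over cellular affine varieties}
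\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isomorphisms between cylinders $X\times\A^m$ and $Y\times\A^n$, where $X$ and $Y$ are smooth factorial complex affine varieties admitting a cell decomposition. We prove that a morphism $X\to Y$ is homotopic to such an isomorphism if and only if it is bijective on integral cohomology and respects the Chern classes. In particular, the $\A^1$-homotopy type and the Chern classes form a complete invariant of these varieties up to stable isomorphism, and every self-equivalence respecting the Chern classes comes from an automorphism of a cylinder.
\end{abstract}
\maketitle

\section*{Introduction}

The smooth surfaces with equation $xy=p(z)$ show how much an affine variety can differ from its cylinders. Isomorphisms between them are governed by the birational geometry of the boundary. J.~Blanc and A.~Dubouloz \cite{BD} factored these into fibered modifications and reversions, and deduced among other things that the surface remembers the roots of $p$ up to an affine transformation. In contrast, the fibre product construction of W.~Danielewski \cite{Dan} shows that the product of the surface with $\A^1$ only remembers the number of roots, that is, the homotopy type. This recalls a theorem of B.~Mazur \cite{Maz}: a homotopy equivalence of closed manifolds which respects the stable tangent bundles becomes homotopic to a diffeomorphism after multiplication by some $\mathbb{R}^n$.

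An isomorphism $X\times\A^m\simeq Y\times\A^n$ between cylinders over smooth affine varieties induces a morphism $X\to Y$, which is an $\A^1$-weak equivalence in the sense of F.~Morel and V.~Voevodsky \cite{MV} and respects the tangent bundles up to trivial summands. One is thus led to two questions.

1) Do the $\A^1$-homotopy type and the tangent bundle of $X$ determine its cylinders of large dimension?

2) Which self-equivalences of $X$ are induced by automorphisms of these cylinders?

\noindent For $\A^1$-fibered surfaces, isomorphisms of cylinders have been studied in depth by refinements of Danielewski's method, see \cite{Dub,FKZ}. In higher dimension, T.~Asanuma \cite{As1,As2} constructed such isomorphisms for families of affine spaces and for certain affine modifications. The classification of varieties up to $\A^1$-homotopy and its relation with cancellation are discussed in \cite{AM} and \cite[\S 3.3]{AO}, and A.~Asok, A.~Dubouloz, M.~Wendt and T.~Wittich \cite{ADWW} recently stressed the analogy between affine modifications and handle attachments. The constructions of isomorphisms just quoted start from a geometric structure shared by the two varieties, such as a quotient or the center of a modification.

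Here we start from the homotopy equivalence alone, and we answer both questions, in every dimension, for factorial varieties which are \emph{cellular} (Definition~\ref{Def:Cellular}). This class contains the higher Danielewski hypersurfaces $x_1y_1+\dots+x_cy_c=p(z)$ with $c\geq2$, the quaternionic projective spaces, and all products of these. Cohomology is that of the complex points, and two morphisms $T\to X$ from an affine variety are called homotopic if they are joined by a morphism $T\times\A^1\to X$. Our main result is the following (Theorem~\ref{Thm:Main} and \S\ref{SubSec:End}).

\begin{thm*}
Let $X$ and $Y$ be smooth, factorial and cellular complex affine varieties.

$a)$ A morphism $f\colon X\to Y$ is homotopic to the morphism induced by an isomorphism $X\times\A^m\simeq Y\times\A^n$, for some $m,n$, if and only if $f^*\colon H^*(Y,\ZZ)\to H^*(X,\ZZ)$ is bijective and sends the total Chern class of $Y$ to that of $X$.

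$b)$ Some cylinder over $X$ is isomorphic to some cylinder over $Y$ if and only if there is an $\A^1$-weak equivalence between $X$ and $Y$ which respects the Chern classes.

$c)$ Two homotopic closed embeddings of a smooth affine variety into $X$ differ by an automorphism of some cylinder $X\times\A^N$. For large $N$, this cylinder is homogeneous under its automorphism group.
\end{thm*}

No suspension or stable range is involved: the theorem applies to the varieties themselves and to their unstable homotopy types. The passage to cylinders cannot be avoided, since cancellation fails already for $\A^4$ \cite{OAI,ADWW}. We obtain no useful bound on $m$ and $n$. Factoriality means that there is no cell of codimension one, so the surfaces $xy=p(z)$ themselves are excluded, and we leave the case of such cells open (Remark~\ref{Rem:Limits}).

Section~\ref{Sec:Prelim} fixes the vocabulary and collects what we need from $\A^1$-homotopy theory. Section~\ref{Sec:Isotopies} shows how to lift homotopies to families of automorphisms, by carrying over to non-linear groups the method of Quillen, Suslin, Lindel and Vorst \cite{Qu,Su,Lin,Vo}. Section~\ref{Sec:Gluing} uses these families to glue affine bundles. The theorem is proved in Section~\ref{Sec:Realization} by induction on the cells, and Section~\ref{Sec:Examples} illustrates it.

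\section{Preliminaries: affine bundles and cellular varieties}\label{Sec:Prelim}

We work over $\CC$. Varieties are smooth and quasi-projective, and connected unless they occur as fibres or strata. The words \emph{space}, \emph{map}, \emph{equivalence}, \emph{simply connected}, \emph{fibre} and \emph{pushout} of spaces refer to $\A^1$-homotopy theory, while a \emph{morphism} is a morphism of schemes. We write $S^{2c-1,c}=\A^c\setminus\{0\}$ and $S^{2c,c}=\A^c/(\A^c\setminus\{0\})$. The mapping space $\Map(T,V)$ is extended to filtered limits $T$ of smooth schemes, such as henselizations, by taking colimits. The locus where a function $s$ on $T$ is invertible is denoted by $T_s$.

\begin{defn}
A morphism $E\to V$ is a \emph{bundle} if, for some $N$, the morphism $E\times\A^N\to V$ is Zariski locally trivial with fibre an affine space. A map $\varphi\colon V\to V'$ between varieties is \emph{simple} if $\varphi=q\circ p^{-1}$ for two bundles $p\colon W\to V$ and $q\colon W\to V'$.
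\end{defn}

\begin{para}\label{Par:Bundles}
Bundles are equivalences and are stable under base change. We use three further facts.

(B1) Every variety $V$ carries a torsor under a vector bundle whose total space is affine \cite{Jou}. We call any bundle over $V$ with affine total space an \emph{affine model} of $V$.

(B2) If $E\to V$ is a bundle and $V$ is affine, some $E\times\A^N$ is a vector bundle over $V$ \cite{BCW}. Hence $E\to V$ has a section and, adding a complementary vector bundle, we get a bundle $V\times\A^{N'}\to E$ over $V$. Together with the homotopy invariance of vector bundles \cite{Lin}, this shows that bundles are stable under composition. Simple maps are therefore stable under composition and inversion.

(B3) A morphism $E\to V$ of affine varieties is a bundle if, for some $N$, the fibres of $E\times\A^N\to V$ over all points, closed or not, are affine spaces of the same dimension. Indeed the morphism is then flat, and Asanuma's theorem \cite[Corollary 3.5]{As1} says that it is stably a vector bundle.
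\end{para}

\begin{lem}\label{Lem:Tangent}
A simple map $\varphi\colon X\to Y$ between affine varieties such that $\varphi^*[T_Y]-[T_X]\in\ZZ\subset K_0(X)$ is induced by an isomorphism of cylinders.
\end{lem}
\begin{proof}
By (B2), $\varphi^{-1}$ is represented by a morphism $Y\times\A^n\to X$ which is a vector bundle $E$. Comparing tangent bundles gives $[E]+[T_X]=\varphi^*[T_Y]+n$, so $E$ is stably trivial.
\end{proof}

\begin{defn}\label{Def:Cellular}
A \emph{cell} is a variety $C$ admitting a bundle $\A^m\to C$. A variety $V$ is \emph{cellular} if there are closed subsets $V=V_0\supset V_1\supset V_2\supset\cdots$, eventually empty, such that each $V_c\setminus V_{c+1}$ is smooth and its connected components are cells of codimension $c$.
\end{defn}

An affine cell becomes an affine space after multiplication by some $\A^N$, by Lemma~\ref{Lem:Tangent}. The cohomology of a cellular variety is free on the classes of the cells, and its Picard group is free on those of codimension one. We call it \emph{factorial} if this group is trivial.

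Recall from \cite{Mo2} that, for $c\geq2$, the sphere $S^{2c,c}$ is $(c-1)$-connected and $[S^{2c,c},S^{2c,c}]=GW(\CC)=\ZZ$, the integer being the topological degree. Maps between finite wedges of such spheres are thus classified by their effect on cohomology.

\begin{lem}\label{Lem:Hurewicz}
Let $V\to K$ be a map of simply connected spaces, with fibre $F$, whose cofibre $K/V$ is a wedge of $r\geq0$ copies of $S^{2c,c}$, where $c\geq2$.

$a)$ The space $F$ is $(c-2)$-connected and $[S^{2c-1,c},F]=[S^{2c,c},K/V]=\ZZ^r$. If $r=0$, the map $V\to K$ is an equivalence.

$b)$ Let $W$ be a wedge of $r$ copies of $S^{2c-1,c}$. Every equivalence $S^1\wedge W\to K/V$ is induced by an equivalence $\Cone(\alpha)\to K$ under $V$, for some $\alpha\colon W\to V$.

$c)$ If a space is built from a point by attaching cones on spheres $S^{2d-1,d}$ with $d<c$, every map from it to $K$ factors through $V$.
\end{lem}
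\begin{proof}
The relative Hurewicz theorem (\cite[Theorem 4.1]{AF}, \cite[Theorem 4.2.1]{AFH}) identifies the first non-zero sheaf $\pi_nF$ with $\pi_{n+1}(K/V)$. This gives $a)$. For $b)$, lift the equivalence to a map $W\to F$. The resulting map $\Cone(\alpha)\to K$ of simply connected spaces has contractible cofibre, so it is an equivalence by $a)$. The obstructions in $c)$ lie in $[S^{2d-1,d},F]=0$.
\end{proof}

\begin{lem}\label{Lem:SimplyConnected}
If a variety $X$ contains a simply connected open subset $V$ whose complement has codimension at least $2$, then $X$ is simply connected.
\end{lem}
\begin{proof}
Let $L$ be a finitely generated field and $x\in X(L)$. Extend $x$ to a morphism from the henselization of $\A^1_L$ at $0$ which sends the generic point into $V$. At this generic point it is homotopic to the base point, so by Nisnevich descent it glues with the constant map on $\A^1_L\setminus\{0\}$. The resulting map $\A^1_L\to X$ joins $x$ to the base point. Hence $X$ is connected \cite[Lemma 6.1.3]{Mo1}, and then $\pi_1V\to\pi_1X$ is surjective by \cite[Theorem 4.1]{AD}.
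\end{proof}

The next lemma replaces the tubular neighbourhood of a cell. Its first half is a variant of Gabber's effacement argument \cite{CTHK}.

\begin{lem}\label{Lem:Tube}
Let $H_m$ be the henselization of $\A^m\times\A^c$ along $\A^m\times\{0\}$, let $H_m^\circ$ be the complement of this subspace, and let $V\to K$ be as in Lemma~$\ref{Lem:Hurewicz}$. A map of pairs $(H_m,H_m^\circ)\to(K,V)$ is determined up to homotopy by the induced map $S^{2c,c}\simeq H_m/H_m^\circ\to K/V$.
\end{lem}
\begin{proof}
We first show by induction on $m$ that $H^i(H_m,\mathbf{A})=0$ for $i>0$ and every strictly $\A^1$-invariant sheaf $\mathbf{A}$. The scheme $H_0$ is henselian local. For $m>0$, a class $\xi$ is defined on an \'etale neighbourhood $T$ of $\A^m$. Zariski and Nisnevich cohomology of $\mathbf{A}$ agree \cite[Chapter 5]{Mo2}, so $\xi$ is supported on a closed subset $C\subset T$ which does not contain $\A^m$. After a linear change of coordinates, $C\cap\A^m$ is finite over $\A^{m-1}$.

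Let $T'$ and $C'$ be obtained by the base change $H_{m-1}\to\A^{m-1}\times\A^c$. By Zariski's main theorem and the henselian property, $C'$ is the disjoint union of a scheme $C_1$ finite over $H_{m-1}$ and a closed subset missing $\A^m$. By Nakayama's lemma, the \'etale morphism $T'\to\A^1\times H_{m-1}$ embeds $C_1$ as a closed subscheme. After removing from $T'$ a closed subset missing $\A^m$, we may therefore assume that $C'=C_1$ and that $T'$ is an \'etale neighbourhood of $C_1$. The morphism $H_m\to T$ still factors through $T'$. By excision $\xi$ comes from $H^i(\A^1\times H_{m-1},\mathbf{A})=H^i(H_{m-1},\mathbf{A})=0$.

By purity we deduce, for $i>0$, that $H^i(H_m^\circ,\mathbf{A})=H^{i+1-c}(\A^m,\mathbf{A}_{-c})$. This group is $H^{c-1}(\A^c\setminus\{0\},\mathbf{A})$ for $i=c-1$ and is zero otherwise. Since $V$ and $K$ are simply connected, $K$ and $F$ have principal Postnikov towers \cite{AFH}. Obstruction theory then gives $[H_m,K]=*$ and $[H_m^\circ,F]=[\A^c\setminus\{0\},F]$. So every map of pairs is pulled back from one defined by an element of $[S^{2c-1,c},F]$, and Lemma~\ref{Lem:Hurewicz} $a)$ concludes.
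\end{proof}

\section{Two basic properties of isotopies}\label{Sec:Isotopies}

\subsection{Families of automorphisms}

\begin{defn}
Let $Y$ be an affine variety. A \emph{family} on $Y\times\A^N$ is an automorphism $\Phi$ of $\A^p\times Y\times\A^N$ over $\A^p$ with $\Phi(0)=\id$. For a $\CC$-algebra $R$, the automorphisms $\Phi(a)$, for all $N$, $\Phi$ and $a\in R^p$, form a group $\Gamma_Y(R)$ acting on $Y^\infty(R)=\bigcup_N(Y\times\A^N)(R)$. Two points $\alpha,\beta$ are \emph{isotopic}, written $\alpha\sim\beta$, if they lie in the same orbit.
\end{defn}

Translations of $\A^N$ form a family, so a point of $Y^\infty(R)$ is isotopic to its projection to $Y(R)$. We call $(R\to R',s)$ a \emph{patching datum} if $s\in R$ is a non-zero-divisor in both rings and $R/s\simeq R'/s$. In that case $R=R'\times_{R'_s}R_s$. The following is Quillen's dilation argument \cite{Qu}.

\begin{lem}\label{Lem:Dilation}
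Let $\Phi$ be a family on $Y\times\A^N$, let $s$ be a non-zero-divisor of a $\CC$-algebra $O$, and let $\cY$ be a flat affine $O$-scheme of finite type with $\cY_s=Y\times\A^N\times\Spec O_s$. Given $l\geq 0$, for all large $m$ the expression
\[\Psi(b,u)=\Phi(s^{-l}b+s^mu)\circ\Phi(s^{-l}b)^{-1}\]
defines an automorphism of $\cY$ over the polynomial ring $O[b,u]$ which is the identity modulo $s$.
\end{lem}
\begin{proof}
The automorphism $\Phi(s^{-l}b+v)\Phi(s^{-l}b)^{-1}$ and its inverse are the identity modulo $v$. They move finitely many generators of $\OO(\cY)$ by elements of the ideal $(v)$ with bounded denominators. Substitute $v=s^mu$.
\end{proof}

\begin{para}\label{Par:Splitting}
For $O=\CC[s]$ and $\cY=Y\times\A^N\times\A^1$, the automorphism $\Psi$ is itself a family, with parameters $(s,b,u)$. If $(R\to R',s)$ is a patching datum, every $a\in s^{-l}(R')^p$ can be written $s^{-l}b+s^mu$ with $b\in R^p$ and $u\in (R')^p$. Hence
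\[\Phi(a)=\Psi(b,u)\,\Phi(s^{-l}b),\qquad\text{and so}\qquad\Gamma_Y(R'_s)=\Gamma_Y(R')\cdot\Gamma_Y(R_s).\]
\end{para}

\begin{lem}\label{Lem:Invariance}
$a)$ If $E\to Y$ is a bundle between affine varieties, two points of $E(R)$ are isotopic if and only if their images are. Isotopy is thus defined on any variety, by lifting to an affine model.

$b)$ If $V$ is open in an affine variety $Y$, points which are isotopic in $V$ are isotopic in $Y$.
\end{lem}
\begin{proof}
$a)$ We claim that $\alpha\sim\beta$ in $Y(R)$ if and only if there are two bundles $p_0,p_1\colon W\to Y$ with a common section and a point of $W(R)$ over $(\alpha,\beta)$. A family gives such data, with $W=\A^p\times Y\times\A^N$. Conversely, by (B2) we may assume that $W=Y\times\A^N$, that $p_0=\pr$, that the section is $Y\times\{0\}$, and that it is the zero section of a vector bundle structure on $p_1$. This vector bundle is the normal bundle of the section, so it is trivial. There is thus an automorphism $\Theta$ of $W$ fixing $Y\times\{0\}$ with $\pr\circ\Theta=p_1$. The conjugate by $\Theta$ of the family of translations moves $(\alpha,0)$ to a point over $\beta$, which proves the claim.

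Now data $W$ for $Y$ give data $E\times_YW\times_YE$ for $E$, and data for $E$ give data for $Y$ by composition.

$b)$ Let $g_1,\dots,g_n$ generate the ideal of $Y\setminus V$ and put $\sigma=\sum a_ig_i$ on $Y\times\A^n$. The fibre $J=\{\sigma=1\}$ is an affine model of $V$, and $(Y\times\A^n)_\sigma=J\times\Gm$. If $\Phi$ is a family on $J\times\A^N$, then by Lemma~\ref{Lem:Dilation} some $\Phi(\sigma^mu)$ is a family on $Y\times\A^{n+N}$, and it restricts to $\Phi$ on $\sigma=1$.
\end{proof}

We also need the standard construction of a dominating spray (compare \cite{Gr,AFKKZ}).

\begin{lem}\label{Lem:Spray}
Assume that all closed points of an affine variety $Y$ are isotopic. Then there is a family $\Phi$ on some $Y'=Y\times\A^N$ such that, for every $y\in Y'$, the orbit map $w\mapsto\Phi(w)y$ is smooth at $0$ and outside a closed subset of codimension at least $2$.
\end{lem}
\begin{proof}
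Given $y\in Y$, choose a family for which the closure of the projection to $Y$ of the orbit of $(y,0)$ has maximal dimension. Composing families shows that this irreducible set contains every point isotopic to $y$, so it is $Y$. The same family works for all points near $y$. Composing finitely many families, and translations on both sides, we obtain $N$ and a family on $Y'$ whose orbit maps are all dominant.

If the orbit map of $y\in Y'$ is smooth at $w_0$, that of the family $\Phi(w_0)^{-1}\Phi(w_0+w)$ is smooth at $0$. This is an open condition on $y$, so a finite composition $\Phi_1$ of such families satisfies it everywhere. Finally, the orbit map of $\Phi_1(w_2)\Phi_1(w_1)$ at $y$ is smooth unless the orbit maps of $y$ at $w_1$ and of $\Phi_1(w_1)y$ at $w_2$ both fail to be smooth, which happens in codimension at least $2$.
\end{proof}

\subsection{Lifting homotopies}

\begin{defn}
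A variety $V$ has the \emph{lifting property} if:

(L1) all points of $V$ over a given local $\CC$-algebra are isotopic;

(L2) for every smooth $\CC$-algebra $R$, every $\alpha\in V(R[u])$ is isotopic to $\alpha(0)$.
\end{defn}

By Lemma~\ref{Lem:Invariance} this property is invariant under simple maps; in particular cells have it. Condition (L2) extends at once to several variables $u$ and to ind-smooth algebras, that is, filtered colimits of smooth ones.

\begin{prop}\label{Prop:Lifting}
Let $Y$ be an affine variety whose closed points are all isotopic, and let $Z\subset Y$ be closed of codimension at least $2$. If $V=Y\setminus Z$ has the lifting property, so does $Y$.
\end{prop}
\begin{proof}
Replacing $Y$ by a cylinder, we take $\Phi$ as in Lemma~\ref{Lem:Spray}, and we fix $y_0\in V(\CC)$. If $L\supset\CC$ is a field and $\alpha\in Y(L[u])$, the set of $(w,u)$ with $\Phi(w)\alpha(u)\in Z$ has codimension at least $2$, so it does not dominate $\A^p_L$. Hence
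\begin{equation}\tag{$*$}
\Phi(w)\alpha\in V(L[u])\quad\text{for general }w\in\CC^p.
\end{equation}
In particular any point over a local ring can be moved into $V$, and (L1) follows from Lemma~\ref{Lem:Invariance} $b)$. We prove (L2) in three steps; we may assume that $R$ is a domain.

\emph{Step $1$: the assertion is local on $\Spec R$.} The set of $f\in R$ such that $\alpha(u+fv)\sim\alpha(u)$ over $R[u,v]$ is an ideal. Suppose that $\alpha(u)=\Phi'(a(u))\alpha(0)$ over $R_f[u]$ for some family $\Phi'$. Then
\[\alpha(u+f^nv)=\Phi'(a(u+f^nv))\,\Phi'(a(u))^{-1}\alpha(u),\]
and for large $n$ the automorphism on the right lies in $\Gamma_Y(R[u,v])$ by \ref{Par:Splitting}. So $f^n$ belongs to the ideal. If $\alpha\sim\alpha(0)$ near every closed point, the ideal thus contains $1$, and we conclude by setting $u=0$.

\emph{Step $2$: every $\alpha\in Y(\CC[x_1,\dots,x_d])$ is isotopic to $y_0$.} We use induction on $d$. Let $h\neq0$ be a function vanishing on $Z$. After a linear change of the $x_i$, the leading coefficient in $x_d$ of the non-zero polynomial $h(\Phi(w)\alpha(x))$ depends only on $w$. For general $w$, the preimage of $Z$ by $\Phi(w)\alpha$ is therefore finite over $\A^{d-1}$. Given a closed point of $\A^{d-1}$, by $(*)$ we can also choose $w$ such that this preimage misses the line above it. Then $\Phi(w)\alpha$ maps $U\times\A^1$ into $V$, for some affine neighbourhood $U$ of the point. As $V$ satisfies (L2), we get $\alpha\sim\alpha|_{x_d=0}$ over $U\times\A^1$, hence globally by Step~1.

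\emph{Step $3$: the general case.} By Step 1 we may take for $R$ the local ring of a closed point of a variety. By $(*)$ and the lifting property of $V$, we have $\alpha\sim y_0$ over $L[u]$, where $L$ is the field of fractions of $R$. So $\alpha=gy_0$ with $g\in\Gamma_Y(R_s[u])$ for some $s\neq0$, which we may assume is not a unit. By Gabber's presentation theorem \cite[Theorem 3.1.1]{CTHK}, after replacing $s$ by an element with the same zero set, there is a patching datum $(P_{\mathfrak m}\to R,s)$, where $P_{\mathfrak m}$ is a localization of a polynomial ring $P$ at a maximal ideal. By \ref{Par:Splitting}, $g=g'g''$ with $g'\in\Gamma_Y(R[u])$ and $g''\in\Gamma_Y((P_{\mathfrak m})_s[u])$. The point $\beta=g'^{-1}\alpha=g''y_0$ is then defined over $P_{\mathfrak m}[u]$. Using (L1) we arrange that $\beta(0)=y_0$. For some $e\in P\setminus\mathfrak m$, the point $\beta(eu)$ is now defined over $P[u]$, so it is isotopic to $y_0$ by Step 2. Substituting $u/e$ for $u$ gives $\beta\sim y_0$, whence $\alpha\sim y_0\sim\alpha(0)$.
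\end{proof}

\subsection{Excision}

We write $A[\Delta^\bullet]$ for the simplicial ring of functions on the algebraic simplices over a ring $A$.

\begin{prop}\label{Prop:Excision}
Let $J$ be an affine variety with the lifting property, $(R\to R',s)$ a patching datum of ind-smooth algebras, and $\cY$ a flat affine $R$-scheme of finite type with $\cY_s\times\A^N\simeq J\times\Spec R_s$. Put $\cS(A)=\cY^\infty(A[\Delta^\bullet])$. Then $\cS(R)$ is the homotopy pullback of
\[\cS(R')\longrightarrow\cS(R'_s)\longleftarrow\cS(R_s).\]
This remains true if $\cS(R)$ and $\cS(R')$ are replaced by the subsets of simplices whose restriction to a given closed subscheme of $\Spec(R/s)$ is a given constant section.
\end{prop}
\begin{proof}
Denote the diagram by $A_1\to C\leftarrow A_2$. Its strict pullback is $\cS(R)$. The simplicial group $G=\Gamma_J(R'_s[\Delta^\bullet])$ acts on $C$, and by (L2) $C$ is a disjoint union of orbits of vertices. For each such orbit $\Omega$, the map $G\times\Omega\to\Omega\times\Omega$, $(g,x)\mapsto(gx,x)$, is a map of homogeneous $(G\times G)$-sets. So $G\times C\to C\times C$ is a Kan fibration, and
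\[P=\{(a_1,a_2,g)\in A_1\times A_2\times G\mid a_1=ga_2\text{ in }C\}\]
is its homotopy pullback to $A_1\times A_2$. The homotopy fibre of $P\to G$ over $1$ is therefore the homotopy pullback of $A_1\to C\leftarrow A_2$, while its fibre is the strict one.

Let $G_2=\Gamma_J(R_s[\Delta^\bullet])$, and let $G_1\subset G$ be the subgroup of elements which extend to automorphisms of a cylinder over $\cY$, defined over $R'[\Delta^\bullet]$ and equal to the identity modulo $s$. Each $G_i$ acts on $A_i$, also in the restricted setting. The map $P\to G$ is equivariant under $G_1\times G_2$, which acts transitively on $G$ by Lemma~\ref{Lem:Dilation} and the first formula of \ref{Par:Splitting}. So $P\to G$ is a simplicial fibre bundle, and its fibre is equivalent to its homotopy fibre.
\end{proof}

\begin{cor}\label{Cor:Naive}
If an affine variety $J$ has the lifting property and $R$ is ind-smooth, then $J(R[\Delta^\bullet])\to\Map(\Spec R,J)$ is a weak equivalence. In particular every map $\Spec R\to J$ is represented by a morphism, and two morphisms which define the same map are isotopic.
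\end{cor}
\begin{proof}
For $\cY=J\times\Spec R$, Proposition~\ref{Prop:Excision} says that the singular construction on $J$ satisfies affine Nisnevich excision. The first assertion is then \cite[Proposition 2.1.3]{AHW}, and the last one follows from (L2).
\end{proof}

\section{Gluing of affine bundles}\label{Sec:Gluing}

Let $B=\Spec\CC[s_1,\dots,s_c]$. For a $B$-scheme $T$, we denote by $T_0$ the fibre over the origin and by $T^\circ$ its complement. We consider two affine varieties $\cX,\cY$ smooth over $B$, a variety $V$ with the lifting property, a morphism $\pi\colon\cY^\circ\to V$ and a map $g\colon\cX^\circ\to V$. We assume that, for each $i$ and some $N$:

(G1) $\cY_{s_i}\times\A^N$ is isomorphic over $V\times B$ to $J\times B_{s_i}$, for an affine model $J$ of $V$;

(G2) on $\cX_{s_i}$, the map $g$ is represented by $\pi\circ\psi_i$, where $\psi_i\colon\cX_{s_i}\times\A^N\to\cY_{s_i}$ is a bundle over $B$.

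\noindent Let $\hat\cX$ be the henselization of $\cX$ along $\cX_0$. A \emph{gluing datum} $(\hat f,h,g)$ consists of $g$, of a $B$-morphism $\hat f\colon\hat\cX\to\cY$, and of a homotopy $h$ between $\pi\circ\hat f$ and $g$ on $\hat\cX^\circ$. Every $B$-morphism $f\colon\cX\to\cY$ defines a triple of this kind by restriction.

\begin{prop}\label{Prop:Gluing}
If $\hat f$ induces a bundle $\cX_0\to\cY_0$, there is a bundle $\cX\times\A^n\to\cY$ over $B$ whose restriction to $\cX\times\{0\}$ defines a triple homotopic to $(\hat f,h,g)$.
\end{prop}
\begin{proof}
\emph{Step $1$: construction of a morphism.} Put $R_0=\OO(\cX)$ and let $R_j$ be the henselization of $R_{j-1}$ along $s_j$. Then $(R_{j-1}\to R_j,s_j)$ is a patching datum and $\Spec R_c=\hat\cX$. Let $U_j=(\Spec R_j)^\circ$, and let $\cS_j$ be the simplicial set of $B$-morphisms $\Spec R_j[\Delta^\bullet]\to\cY^\infty$ which agree with $\hat f$ on $\cX_0$. Composition with $\pi$ gives maps $\cS_j\to\Map(U_j,V)$.

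By (G1), Proposition~\ref{Prop:Excision} and Corollary~\ref{Cor:Naive}, $\cS_{j-1}$ is obtained from $\cS_j$ by homotopy base change along
\[\Map\big(\Spec(R_{j-1})_{s_j},V\big)\longrightarrow\Map\big(\Spec(R_j)_{s_j},V\big).\]
By Nisnevich descent, $\Map(U_{j-1},V)$ is obtained from $\Map(U_j,V)$ in the same way. Letting $j$ vary, we find that $\cS_0$ is the homotopy pullback of
\[\cS_c\longrightarrow\Map(\hat\cX^\circ,V)\longleftarrow\Map(\cX^\circ,V).\]
The gluing datum is thus homotopic to that of a $B$-morphism $f\colon\cX\to\cY$ which agrees with $\hat f$ on $\cX_0$.

\emph{Step $2$: thickening.} By (G2) we may assume, after multiplying $\cX$ by an affine space, that $\psi_i$ is defined on $\cX_{s_i}$. Fix $j$ and write $s=s_j$, $\psi=\psi_j$. By (G1) and Corollary~\ref{Cor:Naive}, $f$ and $\psi$ are isotopic as points of $J$ over $\OO(\cX_s)$. Multiply $\cX$ and $\cY$ by the same affine space, and $f$ and $\psi$ by its identity. Conjugating the isotopy by translations, we get $f=\Phi(a)\psi$ on $\cX_s$, where $\Phi$ is a family acting on $\cY_s$ through (G1) and $a\in\OO(\cX_s)^p$. For large $m$, Lemma~\ref{Lem:Dilation} shows that
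\[f^+(x,u)=\Phi(a(x)+s^mu)\,\Phi(a(x))^{-1}f(x)\]
is a $B$-morphism $\cX\times\A^p\to\cY$, equal to $f(x)$ when $u=0$ or $s=0$.

Over $B_s$ we can use $w=a(x)+s^mu$ as a coordinate instead of $u$, and then $f^+(x,w)=\Phi(w)\psi(x)$. This is the composition of the bundle $\psi\times\id$ with the bundle $(y,w)\mapsto\Phi(w)y$. So $f^+$ is a bundle over $B_s$. We compose it with the projection onto the original $\cY$. The result is homotopic to $f\circ\pr$, so the construction can be repeated.

We perform it for $j=c,c-1,\dots,1$ in this order. The step $j$ makes the morphism a bundle over $\{s_j\neq0\}$, and only composes it with a projection over $\{s_j=0\}$. The final morphism is therefore a bundle over the origin and over each of the sets $\{s_1=\dots=s_{j-1}=0,\ s_j\neq0\}$. These cover $B$, and the relative dimension is the same over all of them because $\cX$ and $\cY$ are smooth over $B$. We conclude by (B3).
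\end{proof}

\section{Realization of equivalences between cellular varieties}\label{Sec:Realization}

The theorem of the introduction will be deduced from the following one, in which the varieties need not be affine.

\begin{thm}\label{Thm:Main}
Every factorial cellular variety has the lifting property. Every map between two such varieties which is bijective on integral cohomology is simple.
\end{thm}

\begin{para}\label{Par:Setting}
In \S\ref{SubSec:SameBasis} and \S\ref{SubSec:ChangeBasis} we fix a cellular variety $V$ which is simply connected and has the lifting property, and a map $V\to K$ as in Lemma~\ref{Lem:Hurewicz}, with $r\geq1$. A \emph{realization} $(X,Z,\theta)$ of $K$ consists of an affine variety $X$, a closed subvariety $Z=Z_1\sqcup\dots\sqcup Z_r$ whose components are affine spaces of codimension $c$, and an equivalence of pairs
\[\theta\colon(X,X\setminus Z)\longrightarrow(K,V)\]
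such that $X\setminus Z\to V$ is simple. The classes $[Z_i]$ form a basis of $H^{2c}(K,V;\ZZ)$, called the \emph{basis} of the realization. We first compare realizations with the same basis, and then show how to change the basis.
\end{para}

\subsection{Realizations with the same basis}\label{SubSec:SameBasis}

\begin{prop}\label{Prop:SameBasis}
If $(X,Z,\theta)$ and $(Y,Z',\theta')$ have the same basis, then $\varphi=\theta'^{-1}\circ\theta\colon X\to Y$ is simple.
\end{prop}
\begin{proof}
We number the components so that $\varphi^*[Z'_i]=[Z_i]$, and put $V'=Y\setminus Z'$.

\emph{Step $1$: fibering $X$ and $Y$ over $B=\A^c$.} The following construction is modelled on the polynomial $x+ax^2$. Let $I$ be the ideal of $Z$. Since vector bundles on affine spaces are trivial, we can choose $x_1,\dots,x_c\in I$ giving a basis of $I/I^2$. Let $g_1,\dots,g_n$ generate $I^2$. On $\cX=X\times\A^{cn}$, with coordinates $a_{ij}$ on the second factor, put
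\[s_i=x_i+\sum_j a_{ij}g_j,\qquad i=1,\dots,c.\]
The $g_j$ have no common zero on $X\setminus Z$. So $(X\setminus Z)\times\A^{cn}\to(X\setminus Z)\times B$ is a torsor under $\mathcal{N}^{\oplus c}$, where $\mathcal{N}$ is the kernel of $(g_j)\colon\OO^n\to\OO$. Along $\tilde Z=Z\times\A^{cn}$ we have $s_i=0$ and $ds_i=dx_i$. Hence $\cX\to B$ is smooth, and for dimension reasons
\[\cX_0=\tilde Z\sqcup J_X,\]
where $J_X$ is an affine model of $X\setminus Z$.

The variety $\cX_{s_i}\times_{X\setminus Z}J_X$ is a torsor under $\mathcal{N}^{\oplus c}$ over each of the affine varieties $\cX_{s_i}$ and $J_X\times B_{s_i}$. On both of them the torsor is trivial and $\mathcal{N}\oplus\OO$ is free. This gives an isomorphism
\[\cX_{s_i}\times\A^{cn}\simeq J_X\times\A^{cn}\times B_{s_i}\qquad\text{over }(X\setminus Z)\times B.\]
Construct $\cY$, with $\cY_0=\tilde Z'\sqcup J_Y$, in the same way. Let $\pi\colon\cY^\circ\to V'$ be the projection and $g\colon\cX^\circ\to V'$ the map induced by $\varphi$. The isomorphism above gives (G1). Since $\varphi\colon X\setminus Z\to V'$ is simple, after multiplying $\cX$ by an affine space it is represented by a bundle $f_0\colon J_X\to J_Y$. This gives (G2).

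\emph{Step $2$: the gluing datum.} We define $\hat f$ on each component of $\hat\cX$, in such a way that the induced map of pairs $(\hat\cX,\hat\cX^\circ)\to(Y,V')$ is homotopic to the one induced by $\varphi$.

The component $\hat J$ containing $J_X$ lies over $X\setminus Z$, so $\varphi$ induces a map $\hat J\to V'$. By Corollary~\ref{Cor:Naive} it is represented by a morphism $\mu\colon\hat J\to J_Y$, and $\mu|_{J_X}$ is isotopic to $f_0$. Extending the parameters of the isotopy from $J_X$ to $\hat J$, we arrange that $\mu|_{J_X}=f_0$. Now $\cY\setminus\tilde Z'$ is a torsor under a vector bundle over $V'\times B$, and $\hat J$ is affine. So the morphism $\hat J\to V'\times B$ given by $\mu$ and the $s_i$ has a lift $\hat f$ which extends $f_0$. It has the required property.

The component containing $\tilde Z_i\simeq\A^m$ is isomorphic to the scheme $H_m$ of Lemma~\ref{Lem:Tube}, by means of the $s_j$ and of lifts of coordinates on $\tilde Z_i$. Choose a linear surjection $\tilde Z_i\to\tilde Z'_i$. As $\cY\to B$ is smooth, it extends to a $B$-morphism $\hat f$ on the henselization \cite{El}. This morphism is transversal to $\tilde Z'$, pulls $\tilde Z'_i$ back to $\tilde Z_i$, and misses the other components. It therefore induces the same map $S^{2c,c}\to Y/V'$ as $\varphi$, and Lemma~\ref{Lem:Tube} provides the homotopy of pairs.

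Let $h$ be the restriction of these homotopies to $\hat\cX^\circ$. Proposition~\ref{Prop:Gluing} yields a bundle $\cX\times\A^{n'}\to\cY\to Y$. By Nisnevich descent, $\Map(\cX,Y)$ is the homotopy pullback of $\Map(\hat\cX,Y)$ and $\Map(\cX^\circ,Y)$ over $\Map(\hat\cX^\circ,Y)$. Since $h$, viewed in $Y$, extends over $\hat\cX$, this bundle represents $\varphi$.
\end{proof}

\subsection{Changing the basis}\label{SubSec:ChangeBasis}

A change of sign or a handle slide will be obtained by exhibiting two cell structures on one variety.

\begin{prop}\label{Prop:Construction}
Let $n_1,\dots,n_q\geq2$ satisfy $\sum(n_j-1)=r$. Let $\varepsilon_{j,\zeta}$, for $1\leq j\leq q$, $\zeta^{n_j}=1$ and $\zeta\neq1$, be a basis of $H^{2c}(K,V;\ZZ)$, and put $\varepsilon_{j,1}=-\sum_{\zeta\neq1}\varepsilon_{j,\zeta}$. There are an affine variety $M$, an equivalence $\theta\colon M\to K$ and disjoint closed subvarieties $Z_{j,\zeta}\subset M$, indexed by all $j$ and all $\zeta$ with $\zeta^{n_j}=1$, with the following property. If $Z$ is the union of the $Z_{j,\zeta}$ with one value of $\zeta$ omitted for each $j$, then $(M,Z,\theta)$ is a realization in which $[Z_{j,\zeta}]=\varepsilon_{j,\zeta}$.
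\end{prop}
\begin{proof}
We call such unions $Z$ \emph{admissible}, and write $Z^1$ for the one which omits $\zeta=1$ for every $j$. The same letters denote the corresponding subsets of all the varieties below.

\emph{Step $1$: a wedge of $V$ with spheres.} Apply the construction of Lemma~\ref{Lem:Invariance} $b)$ to the open cell of an affine model of $V$, and multiply by an affine space. We obtain an affine model $J$ of $V$ and a function $\sigma\colon J\to\A^1$ which has a section and satisfies $J_\sigma\simeq\Gm\times\A^d$. We may also assume that $J$ carries a family as in Lemma~\ref{Lem:Spray}.

Put $e=c-1$ and let $D$ be the variety, smooth over the $\sigma$-line, with equations
\[(\sigma-j)y_{j1}+x_{j2}y_{j2}+\dots+x_{je}y_{je}=z_j^{n_j}-1,\qquad j=1,\dots,q.\]
The subsets $Z_{j,\zeta}=\{\sigma=j,\ x_{j2}=\dots=x_{je}=0,\ z_j=\zeta\}$ are disjoint affine spaces of codimension $e$. So are their preimages in $Q=J\times_{\A^1}D$. Let $\rho\colon Q\to J$ be the projection. For admissible $Z$, all the fibres of $(\sigma,x)\colon D\setminus Z\to\A^{1+q(e-1)}$ are affine spaces of dimension $qe$. By (B3), $D\setminus Z$ is a cell, and $\rho$ induces a bundle from any affine model of $Q\setminus Z$ to $J$.

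The section of $\sigma$ gives a morphism $D\to Q$, which is an equivalence on $D_\sigma$ and on $D_\sigma\setminus Z^1$. Comparing the covers $D=(D\setminus Z^1)\cup D_\sigma$ and $Q=(Q\setminus Z^1)\cup Q_\sigma$, we see that $Q$ is the pushout of $Q\setminus Z^1$ and $D$ along $D\setminus Z^1$. In other words $Q\simeq J\vee D$, the map $\rho$ collapses $D$, and by purity $D$ is a wedge of $r$ copies of $S^{2e,e}$. Thus $W=D\wedge\Gm$ is a wedge of $r$ copies of $S^{2c-1,c}$.

\emph{Step $2$: the attaching map.} Let $\alpha\colon W\to J$ be a pointed map, to be chosen later. Let $\gamma\colon Q\times\Gm\to J$ be the map given by the projection on $J\times\Gm$ and by $D\times\Gm\to W\to J$ on $D\times\Gm$. By Corollary~\ref{Cor:Naive} we can take it to be a morphism. We claim that
\begin{equation}\tag{$**$}
\gamma\text{ is homotopic to }\rho\circ\pr\text{ on }(Q\setminus Z)\times\Gm,\text{ for every admissible }Z.
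\end{equation}
If $c=2$, then $\alpha$ is trivial because $J$ is simply connected, and this holds on all of $Q\times\Gm$. If $c\geq3$, consider the section of $\rho$ given by $x_{j2}=1$, $y_{j2}=-1$, the other coordinates $x,y,z$ being zero. It misses every $Z_{j,\zeta}$, so it is an equivalence onto each $Q\setminus Z$. The claim thus reduces to the case $Z=Z^1$, where it holds by definition.

\emph{Step $3$: construction of $M$.} Embed $Q$ in some $\A^k$ and let $t$ be the coordinate on $\Gm$. The graph of $\gamma$ gives a closed embedding $\iota\colon Q\times\Gm\to J\times\A^k\times\Gm$ over $\Gm$. Since $K_0(Q\times\Gm)=K_0(Q)$, we can make its normal bundle trivial by replacing $Q$ with the total space of a suitable vector bundle and enlarging $k$. This does not affect the conclusions of Steps 1 and 2.

Let $A$ be the $\CC[t]$-algebra generated by the coordinates of $\A^k$ and by generators of $\OO(J)$ multiplied by a high power of $t$. Then $A_t=\OO(J\times\A^k\times\Gm)$, and $\iota^*$ maps $A$ onto $\OO(Q)[t]$. Let $I$ be the kernel, let $f_1,\dots,f_n\in I$ give a basis of $(I/I^2)_t$, and put $I'=(f_1,\dots,f_n)+I^2$. We have $t^lI\subset I'$ for some $l$. For a large integer $m>2l$, we define $M$ as the affine modification
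\[M=\Spec A[t^{-m}I'].\]
Thus $M_t=J\times\A^k\times\Gm$. Since $I\subset t^{m-l}\OO(M)$, both $I$ and $t^{-m}I^2$ vanish on the fibre $M_0=\{t=0\}$. So $\OO(M_0)$ is generated by $\OO(Q)$ and the functions $t^{-m}f_i$.

The family on $J$ and the translations of $\A^k$ give a family $\Phi$ whose orbit maps are smooth at $0$. Choose a matrix $\lambda$ of functions on $Q\times\Gm$ such that $f_i(\Phi(\lambda v)\iota)\equiv v_i$ modulo $(v_1,\dots,v_n)^2$. For large $m$, the formula
\[\tau(x,v,t)=\Phi\big(t^m\lambda(x,t)v\big)\,\iota(x,t)\]
defines a morphism $\tau\colon Q\times\A^n\times\A^1\to M$ over $\A^1$. Indeed, $\tau^*a\equiv\iota^*a$ for $a\in A$, $\tau^*(t^{-m}f_i)\equiv v_i$ and $\tau^*(t^{-m}I^2)\equiv0$, all modulo $t\,\OO(Q)[v,t]$. These congruences also show that $\tau$ induces an isomorphism $Q\times\A^n\simeq M_0$. Hence $M\to\A^1$ is smooth and $\tau$ is \'etale along $t=0$. We take for $Z_{j,\zeta}\subset M$ the image of $Z_{j,\zeta}\times\A^n\times\{0\}$, an affine space of codimension $c$.

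\emph{Step $4$: the open parts.} Let $i\colon J\to M$ be the inclusion of $J\times\{0\}\times\{1\}$. We show that $i\colon J\to M\setminus Z$ is simple for every admissible $Z$. Let $\cX$ be an affine model of $M\setminus Z$, let $\cY=J\times\A^1$, and let $g\colon\cX_t\to M_t\to J$ be the projection. Conditions (G1) and (G2) hold over $B=\A^1$. The morphism $\hat\cX\to M$ lifts through $\tau$ to $(Q\setminus Z)\times\A^n\times\A^1$, and composing with $(\rho,t)$ gives $\hat f\colon\hat\cX\to\cY$. By Step 1 it is a bundle over $t=0$. On $\hat\cX^\circ$, the map $g$ is the pullback of the $J$-component of $\tau$. The latter is homotopic to $\gamma$ by scaling $v$, hence to $\rho$ by $(**)$. Proposition~\ref{Prop:Gluing} now gives a simple map $M\setminus Z\to J$ which restricts to $g$, and $i$ is its inverse.

\emph{Step $5$: the homotopy type.} By Nisnevich excision for $\tau$, the space $M$ is the pushout of
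\[Q\stackrel{\pr}{\longleftarrow}Q\times\Gm\stackrel{(\gamma,t)}{\longrightarrow}J\times\Gm,\]
and $M\setminus Z^1\simeq J$ is obtained by replacing $Q$ with $Q\setminus Z^1\simeq J$. As $Q\simeq J\vee D$, it follows that $M$ is the pushout of $D\leftarrow D\wedge(\Gm)_+\to J$. Since $D$ is a suspension, the two projections give an equivalence $D\wedge(\Gm)_+\simeq D\vee W$. Therefore $M\simeq\Cone(\alpha)$ under $J$.

The induced identification $M/(M\setminus Z^1)\simeq D\wedge(\A^1/\Gm)\simeq S^1\wedge W$ does not involve $\alpha$. The components of $Z^1$ thus define a basis of $H^{2c}(S^1\wedge W)$ independent of $\alpha$. By Lemma~\ref{Lem:Hurewicz} $b)$, we can choose $\alpha$ and an equivalence $\theta\colon M\to K$ under $J\simeq V$ such that $[Z_{j,\zeta}]=\varepsilon_{j,\zeta}$ for $\zeta\neq1$. By Step 4, $(M,Z,\theta)$ is then a realization for every admissible $Z$. Finally, $\bigcup_\zeta Z_{j,\zeta}$ is cut out transversally by $e$ global functions on $M_0$, so $\sum_\zeta[Z_{j,\zeta}]=0$ in $H^{2c}(M)$. The map $H^{2c}(M,J)\to H^{2c}(M)$ is injective since $J$ has no odd cohomology, whence $[Z_{j,1}]=\varepsilon_{j,1}$.
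\end{proof}

\begin{cor}\label{Cor:Unique}
For any two realizations $(X,Z,\theta)$ and $(Y,Z',\theta')$, the map $\theta'^{-1}\circ\theta$ is simple. Moreover $X$ has the lifting property.
\end{cor}
\begin{proof}
By Proposition~\ref{Prop:Construction} every basis has a realization. Two bases are realized on the same pair $(M,\theta)$ if they differ by the sign of one vector (take all $n_j=2$), or by a substitution $(\varepsilon_1,\varepsilon_2)\mapsto(\varepsilon_1,-\varepsilon_1-\varepsilon_2)$ (take $n_1=3$). These operations and permutations generate $\mathrm{GL}_r(\ZZ)$. The first assertion therefore follows from Proposition~\ref{Prop:SameBasis}.

For the second, we may then replace $X$ by the variety $M$ with all $n_j=2$. It has two disjoint admissible subsets. Their complements cover $M$, meet each other, and have the lifting property. By Lemma~\ref{Lem:Invariance} $b)$ all closed points of $M$ are isotopic, and Proposition~\ref{Prop:Lifting} applies.
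\end{proof}

\subsection{End of the proof}\label{SubSec:End}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$]
We argue by induction on $c\geq1$, for varieties whose cells have codimension at most $c$. We prove at the same time that they are simply connected and are built from a point by attaching cones on spheres $S^{2d-1,d}$ with $d\leq c$. For $c=1$ they are cells, and everything is clear.

Let $c\geq2$ and let $X$ have a cell of codimension $c$. Passing to an affine model, we assume that $X$ is affine and that the components of $Z=X_c$ are affine spaces. The induction hypothesis applies to $X\setminus Z$. By Lemma~\ref{Lem:SimplyConnected}, $X$ is simply connected, and by purity $X/(X\setminus Z)$ is a wedge of copies of $S^{2c,c}$. Lemma~\ref{Lem:Hurewicz} $b)$ gives the description by cones. Moreover $(X,Z,\id)$ is a realization of $X$, so $X$ has the lifting property by Corollary~\ref{Cor:Unique}.

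Let $\varphi\colon X\to Y$ be bijective on cohomology. Then $X$ and $Y$ have the same number of cells in each codimension. We prepare $Y$ and $Z'=Y_c$ in the same way. By Lemma~\ref{Lem:Hurewicz} $c)$, $\varphi$ comes from a map of pairs $(X,X\setminus Z)\to(Y,Y\setminus Z')$. The cohomology of the open part is that of the variety in degrees less than $2c$, and the reduced cohomology of the cofibre is that of the variety in degree $2c$. So $X\setminus Z\to Y\setminus Z'$ is simple by induction, and the map of cofibres is an equivalence. The cofibre of $\varphi$ is then contractible, and $\varphi$ is an equivalence by Lemma~\ref{Lem:Hurewicz} $a)$. Thus $(X,Z,\varphi)$ and $(Y,Z',\id)$ are two realizations of $K=Y$ over $V=Y\setminus Z'$, and $\varphi$ is simple by Corollary~\ref{Cor:Unique}.
\end{proof}

\begin{proof}[Proof of the theorem of the introduction]
By Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Naive}, every map from an affine variety to $X$ or $Y$ is represented by a morphism. Two representatives are isotopic, hence homotopic by scaling the parameters of the isotopy. So $b)$ follows from $a)$.

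The conditions in $a)$ are clearly necessary. If they hold, $f$ is simple by Theorem~\ref{Thm:Main}. The Chern character $K_0(X)\to H^*(X,\mathbb{Q})$ is injective. Indeed, by induction on the strata an element of its kernel vanishes outside the last stratum $\bigsqcup Z_i$, so it equals $\sum m_i[\OO_{Z_i}]$, and its Chern character is $\sum m_i[Z_i]$. Hence $f^*[T_Y]-[T_X]\in\ZZ$, and Lemma~\ref{Lem:Tangent} applies.

For $c)$, let $\alpha,\beta\colon T\to X$ be homotopic closed embeddings. By (L2), $\beta=\Phi(a)\alpha$ in some cylinder $X'$ over $X$, with $a\in\OO(T)^p$. Choose $a_\alpha,a_\beta\in\OO(X')^p$ with $a_\alpha\circ\alpha=a=a_\beta\circ\beta$. The automorphisms
\[(x,w)\mapsto(x,w+a_\alpha(x)),\qquad(x,w)\mapsto(\Phi(w)x,w),\qquad(x,w)\mapsto(x,w-a_\beta(x))\]
of $X'\times\A^p$, applied in this order, send $(\alpha,0)$ to $(\beta,0)$. Finally, on the cylinder of Lemma~\ref{Lem:Spray} every orbit of the automorphism group contains a dense open subset, so there is only one orbit.
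\end{proof}

\section{Explicit examples}\label{Sec:Examples}

\subsection{Hypersurfaces with equation $x_1y_1+\dots+x_cy_c=p(z)$}

Let $c\geq2$, let $p$ have degree $r+1$ and simple roots, and let $D_{c,p}\subset\A^{2c+1}$ be this hypersurface. Each root $\zeta$ gives an affine space $\{x=0,\ z=\zeta\}$ of codimension $c$. As in Step 1 of Proposition~\ref{Prop:Construction}, the complement of $r$ of them is a cell. So $D_{c,p}$ is factorial and cellular, and its Chern classes vanish.

\begin{cor}
Let $X$ be a cellular affine variety with $c_c(T_X)=0$ whose cells, apart from the open one, are $r$ cells of codimension $c\geq2$. Then some cylinder over $X$ is isomorphic to a cylinder over $D_{c,p}$. Moreover, for large $N$, the action of $\mathrm{Aut}(X\times\A^N)$ on $H^{2c}(X,\ZZ)$ gives the whole group $\mathrm{GL}_r(\ZZ)$.
\end{cor}
\begin{proof}
Both varieties are equivalent to a wedge of $r$ copies of $S^{2c,c}$, and every integer matrix is induced by a self-map of this wedge. Apply the theorem to an equivalence between them and to finitely many generators of $\mathrm{GL}_r(\ZZ)$.
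\end{proof}

This contrasts with the surfaces $xy=p(z)$: by \cite{BD}, their automorphism groups are generated by an involution and the automorphisms of one $\A^1$-fibration, and these only permute the classes of the lines $\{x=0,\ z=\zeta\}$ up to a common sign.

\subsection{Varieties with non-trivial cup products}

\begin{example}
The quaternionic projective space $\mathrm{HP}^n=\mathrm{Sp}_{2n+2}/(\mathrm{Sp}_2\times\mathrm{Sp}_{2n})$ has a filtration with one stratum in each codimension $0,2,\dots,2n$, each of which is the quotient of an affine space by a free action of $\mathbb{G}_a$ \cite{PW}. It is thus factorial and cellular. Products of factorial cellular varieties are again of this type. Let $Y$ be any product of varieties $\mathrm{HP}^n$ and $D_{c,p}$, and let $X$ be a cellular affine variety with a morphism $X\to Y$ which is bijective on integral cohomology. Then $X$ is factorial, as $H^2(X,\ZZ)=0$. By Theorem~\ref{Thm:Main} and (B2), some cylinder over $Y$ is the total space of a vector bundle over $X$. This bundle can be taken to be trivial if the morphism respects the Chern classes.
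\end{example}

\begin{rem}\label{Rem:Limits}
The absence of cells of codimension one is used in two ways. It allows a line to be moved off the closed strata in Proposition~\ref{Prop:Lifting}, and it makes the varieties simply connected, so that a change of cells is described by a matrix with integer entries. We do not know whether Theorem~\ref{Thm:Main}, stated for $\A^1$-weak equivalences, holds for all cellular varieties.
\end{rem}

\end{document}
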